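\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}

\title[Planar shock profiles in the whole space]{Nonlinear stability and time-decay rates of planar shock profiles for the Boltzmann equation and for viscous conservation laws in the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}
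\subjclass[2020]{Primary 35Q20, 35L67; Secondary 76P05, 35B35, 35B40.}
\keywords{Boltzmann equation, planar shock profiles, hyperbolic--parabolic systems, multidimensional stability, negative Sobolev spaces.}

\begin{document}

\begin{abstract}
We prove that weak planar shock profiles of the hard-sphere Boltzmann equation are nonlinearly stable in $\R^3$ and in $\R^2$. Small localized perturbations in $\R^3$ decay like $(1+t)^{-1/2}$ in $H^2_xL^2_v$ and like $(1+t)^{-1}$ in $L^\infty_xL^2_v$. No zero-mass condition, transverse periodicity, or spectral hypothesis is imposed, and the admissible size of the perturbation is independent of the shock strength. The same conclusions hold for weak extreme shocks of every symmetric hyperbolic--parabolic system that satisfies the Shizuta--Kawashima condition and M\'etivier's convexity condition. Both results follow from one weighted $\dot H^{-1}$ estimate for the conserved quantities.
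\end{abstract}

\maketitle

\section{Introduction}

\subsection{The equations and background}

A dilute gas of hard spheres is described by the Boltzmann equation
\begin{equation}\label{boltz}
F_t+\sum_{j=1}^dv_j\p_jF=Q(F,F),\qquad x=(x_1,x_\perp)\in\R\times\R^{d-1},\quad v\in\R^3,
\end{equation}
where $d\in\{2,3\}$ and $Q$ is the symmetric bilinear operator determined by
\[
Q(F,F)(v)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\sigma|\,\bigl[F(\tilde v)F(\tilde v_*)-F(v)F(v_*)\bigr]\dd\sigma\dd v_*,
\]
with $\tilde v=v-((v-v_*)\cdot\sigma)\sigma$ and $\tilde v_*=v+v_*-\tilde v$. We also consider systems of viscous conservation laws
\begin{equation}\label{vcl}
U_t+\p_j\Phi_j(U)=\p_j\bigl(B_{jk}(U)\p_kU\bigr),\qquad U\in\R^n,
\end{equation}
with smooth coefficients and possibly degenerate viscosity. Repeated indices are summed from $1$ to $d$. In both models a shock wave is a smooth traveling front depending on $x_1-st$. We ask whether it attracts nearby solutions that depend on all the space variables.

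Weak Boltzmann shock profiles were constructed by Caflisch and Nicolaenko \cite{CN82}, and M\'etivier and Zumbrun \cite{MZ09} obtained sharp bounds for them. In one space dimension, Liu and Yu \cite{LY04} proved their positivity and their stability under zero-mass perturbations. Yu \cite{Yu10} removed the mass condition, and Wang and Wang \cite{WW15} treated two shocks. Deng and Xu \cite{DX24} proved stability in the periodic channel $\R\times\mathbb T^2$, where the nonzero transverse modes obey a Poincar\'e inequality. To our knowledge, the problem in the whole space has remained open.

For \eqref{vcl}, the one-dimensional energy method for weak shocks goes back to Matsumura and Nishihara \cite{MN85} and Goodman \cite{Go86}. Humpherys and Zumbrun \cite{HZ02} proved one-dimensional spectral stability for general symmetric hyperbolic--parabolic systems. In several dimensions, Goodman \cite{Go89} treated scalar equations, and Zumbrun \cite{Zu01,Zu04} reduced nonlinear stability for systems to conditions on an Evans function. Freist\"uhler and Szmolyan \cite{FS10} proved spectral stability of weak extreme shocks of symmetric systems with Laplacian viscosity, under the convexity condition from M\'etivier's inviscid theory \cite{Me90}. For gas dynamics the Evans function was studied numerically in \cite{HLZ17}, and Huang and Xu \cite{HX26} recently proved the nonlinear stability of planar shocks for the Navier--Stokes--Fourier equations in $\R^3$. We know of no unconditional result for general systems with physical viscosity.

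Our starting point is the work of Duan, Huang, Li, and Xu \cite{DHLX26} on planar rarefaction waves of the Navier--Stokes--Fourier system. They correct the perturbation by first derivatives of the other characteristic families and measure the result in a weighted $\dot H^{-1}(\R^3)$ norm. In that norm the slope of the background wave acts with the opposite sign to the one it has in $L^2$. We develop a version of this method that uses no identity special to gas dynamics and tolerates kinetic remainders, and we apply it to shocks.

\subsection{The shock profiles and main results}

Fix a state $U_*$. For \eqref{vcl} we make three assumptions.
\begin{enumerate}
\item[(H1)] Near $U_*$, a smooth change of unknowns $U\mapsto W=(W^I,W^{II})$ brings \eqref{vcl} to the normal form of \cite{KS88},
\begin{equation}\label{normal}
\mathsf A_0(W)W_t+\mathsf A_j(W)\p_jW=\mathsf B_{jk}(W)\p_j\p_kW+\mathsf g(W)[\nabla W,\nabla W].
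\end{equation}
Here $\mathsf A_0,\dots,\mathsf A_d$ are symmetric, $\mathsf A_0$ is block diagonal and positive definite, $\mathsf g=(0,\mathsf g^{II})$ is quadratic in $\nabla W$, and $\mathsf B_{jk}=\operatorname{diag}(0,\mathsf b_{jk})$. The block $W^I$ may be empty. For $\xi\ne0$, the symmetric part of $\xi_j\xi_k\mathsf b_{jk}$ is positive definite, and no eigenvector of $\xi_jD\Phi_j(U_*)$ lies in the kernel of $\xi_j\xi_kB_{jk}(U_*)$.
\item[(H2)] The smallest eigenvalue $\lambda(U)$ of $D\Phi_1(U)$ is simple and genuinely nonlinear at $U_*$. Its unit eigenvector $r$ at $U_*$ is oriented so that $\gamma=\nabla\lambda(U_*)\cdot r>0$.
\item[(H3)] If $\zeta=(\zeta_2,\dots,\zeta_d)\ne0$, then $r$ is not an eigenvector of $\sum_{j\ge2}\zeta_jD\Phi_j(U_*)$.
\end{enumerate}
By second-order perturbation theory, (H3) says that the smallest characteristic speed in the direction $(1,\zeta)$ has a definite Hessian at $\zeta=0$. This is M\'etivier's condition. Shocks of the largest family are covered by reflecting $x_1$.

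By \emph{weak profiles} we mean a family of traveling waves $\bar U(x_1-st)$ with end states $U_\pm$, one of which is $U_*$, and strength $\delta=|U_+-U_-|$, such that
\begin{equation}\label{profile}
|s-\lambda(U_*)|\le C\delta,\qquad
|\p_1^k(\bar U-U_\pm)|\le C_k\delta^{k+1}e^{-c_k\delta|x_1|}\quad(\pm x_1\ge0,\ k\ge0),
\end{equation}
with positive constants independent of $\delta$. These are the usual bounds for the small profiles given by center manifold theory \cite{MP85,Pe84}.

For \eqref{boltz}, let $U\in\R^5$ be the vector of mass, momentum, and energy densities, $M_U$ the Maxwellian with these moments, and $\Phi_j$ the Euler fluxes. By scaling and Galilean invariance we take
\[
M_{U_*}=\mu=(2\pi)^{-3/2}e^{-|v|^2/2}.
\]
We use the existence theorem of \cite{MZ09} in the following form. Every sufficiently weak Lax $1$-shock $(U_-,U_+,s)$ of the Euler equations with $U_*\in\{U_-,U_+\}$ has a profile $\bar F(x_1-st,v)$ solving \eqref{boltz}, and
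\begin{equation}\label{kprofile}
\bigl\|\langle v\rangle^2\mu^{-1/2}\p_1^k(\bar F-M_{U_\pm})\bigr\|_{L^2_v}\le C_k\delta^{k+1}e^{-c_k\delta|x_1|}\qquad(\pm x_1\ge0,\ k\ge0).
\end{equation}
In particular, the moments $\bar U$ of $\bar F$ satisfy \eqref{profile}.

In both theorems we fix the exponent
\begin{equation}\label{exponent}
a=\tfrac12\quad\text{if }d=3,\qquad 0<a<\tfrac14\quad\text{if }d=2.
\end{equation}

\begin{theorem}\label{thm:B}
There are $\delta_*,\varepsilon_*,C>0$ with the following property. Let $\bar F$ be the above profile, with $0<\delta\le\delta_*$, and let
\[
\varepsilon=\|\langle v\rangle f_0\|_{H^2_xL^2_v}+\|\langle x\rangle^2f_0\|_{H^2_xL^2_v}\le\varepsilon_*.
\]
Then \eqref{boltz} with datum $\bar F+\sqrt\mu f_0$ has a unique global solution $F=\bar F(x_1-st,v)+\sqrt\mu f$ with
\[
\langle v\rangle f\in C([0,\infty);H^2_xL^2_v),\qquad \langle v\rangle^{3/2}f\in L^2_{\rm loc}([0,\infty);H^2_xL^2_v).
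\]
For all $t\ge0$ it satisfies
\[
\|\langle v\rangle f(t)\|_{H^2_xL^2_v}\le C\varepsilon(1+t)^{-a},
\qquad\text{and, if }d=3,\qquad
\|f(t)\|_{L^\infty_xL^2_v}\le C\varepsilon(1+t)^{-1}.
\]
\end{theorem}

\begin{theorem}\label{thm:V}
Assume \textup{(H1)--(H3)}, and let a family of weak profiles of \eqref{vcl} be given. There are $\delta_*,\varepsilon_*,C>0$ such that, whenever $0<\delta\le\delta_*$ and
\[
\varepsilon=\|f_0\|_{H^4(\R^d)}+\|\langle x\rangle^2f_0\|_{H^2(\R^d)}\le\varepsilon_*,
\]
system \eqref{vcl} with datum $\bar U+f_0$ has a unique global solution $U=\bar U(x_1-st)+f$ with $f\in C([0,\infty);H^4)$. For all $t\ge0$ it satisfies
\[
\|f(t)\|_{H^4}\le C\varepsilon(1+t)^{-a},
\qquad\text{and, if }d=3,\qquad
\|f(t)\|_{L^\infty}\le C\varepsilon(1+t)^{-1}.
\]
\end{theorem}

\begin{remark}
The constants $\varepsilon_*$ and $C$ do not depend on $\delta$, and the limiting profile is not shifted. Theorem~\ref{thm:V} covers barotropic and heat-conducting viscous gases with any thermodynamically stable, genuinely nonlinear equation of state and state-dependent transport coefficients. For the Navier--Stokes--Fourier equations in $\R^3$ it overlaps with \cite{HX26}, and we claim no priority there. We do not treat strong shocks, intermediate families, or systems such as magnetohydrodynamics that are symmetrizable only modulo a constraint.
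\end{remark}

\subsection{Main difficulties}

\subsubsection{Compression and small transverse frequencies}
Let $z$ be the perturbation of the conserved quantities. The $L^2$ energy estimate contains $\int|\bar U'||z|^2\dd x$ with the unfavorable sign, while only $\nabla z$ is dissipated. In one dimension the sign is reversed by integrating $z$ in $x_1$. In $\R^d$ this integration destroys the structure of the transverse fluxes, and no spectral gap separates the planar mode from the others.

\subsubsection{Transverse derivatives of the potential}
An $\dot H^{-1}$ estimate for $z$ is an estimate for the full gradient of a potential $h$. The sign reversal benefits only $r\cdot\p_1h$. The components $r\cdot\nabla_\perp h$ still see the unfavorable sign. They belong to the same family as the shock, so a monotone weight does not damp them directly.

\subsubsection{Degenerate dissipation and nonzero mass}
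The viscosity in \eqref{vcl} is not strictly parabolic, and the moments of \eqref{boltz} satisfy no closed system. Moreover, when $d=2$, localized data of nonzero mass do not belong to $\dot H^{-1}$.

\subsection{Main ideas and outline of the proof}

\subsubsection{The corrected variable and its potential}
Following \cite{DHLX26}, we pass to $\tilde z=z+\cK z$, where $\cK$ is a first-order operator with constant coefficients. Its commutator with the transport operator makes the diffusion strictly parabolic. In \cite{DHLX26} the potential solves a weighted elliptic equation. Here it solves the adjoint evolution equation, so no elliptic coercivity estimate is needed.

\subsubsection{A replacement for the vorticity}
We weight the energy by a primitive of the compression rate, as in \cite{Go86} and as with the monotone phase of \cite{DHLX26}. The latter paper controls the transverse derivatives through an additional vorticity term. In its place we add the square of
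\[
p_0=A_j^\top\p_jh,
\]
where the $A_j$ are the flux Jacobians along the profile, in the frame of the shock. Since the profile is steady, $p_0$ obeys the same hyperbolic equation as $h$. By (H3), the resulting energy flux is positive on every component of $\nabla h$ except $r\cdot\p_1h$, which is the component damped by compression.

\subsubsection{Remainders and decay}
The outcome is Proposition~\ref{prop:macro}, which bounds $z$ in $L^2_{t,x}$ uniformly in $\delta$ and allows general remainders. All other estimates can then be made at the constant state $U_*$. In particular, one global Maxwellian suffices for \eqref{boltz}. Decay comes from commuting the linearized flow with transverse multipliers and time translations. We close the nonlinear argument with a damping estimate, as in \cite{Zu04}.

Section~\ref{sec:macro} proves the $\dot H^{-1}$ estimate. Sections~\ref{sec:B} and \ref{sec:V} apply it to the two models, and Section~\ref{sec:global} proves both theorems.

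\subsection{Notation and function spaces}

From now on we work in the frame of the shock, and a prime denotes $\p_1$. Constants $c,C>0$ are independent of $\delta$ and of time, $o_\delta(1)$ tends to zero with $\delta$, and $\delta$ is always taken small. We write $\|\cdot\|$ for the norm of $L^2(\R^d)$, $\xi=(\xi_1,\zeta)$ for the Fourier variable, and
\[
\varpi(x_1)=\delta^2e^{-c_*\delta|x_1|},\qquad c_*=\min\{c_0,c_1,c_2\}.
\]
Thus $|\bar U-U_*|\le C\delta$ and $|\bar U'|\le C\varpi$. We freely make linear changes of the conserved variables, which alter $\delta$ by a bounded factor.

For \eqref{boltz}, we set $\cH=H^2_xL^2_v$ and $\|f\|_\cY=\|\langle v\rangle f\|_\cH$, and $z$ denotes the conserved moments of $\sqrt\mu f$. For \eqref{vcl}, we set $\cH=H^2$, $\cY=H^4$, and $z=f$. In both cases,
\[
\|f\|_\cX^2=\|f\|_\cH^2+\|z\|_{\dot H^{-1}}^2.
\]
Let $T(t)$ be the solution operator on $\cH$ of the equation linearized at the profile. Sections~\ref{sec:B} and \ref{sec:V} establish the two bounds
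\begin{align}
\sup_{t\ge0}\|T(t)g\|_\cX+\|T(\cdot)g\|_{L^2(0,\infty;\cH)}&\le C\|g\|_\cX,\label{L1}\\
\sup_{0\le t\le1}\|T(t)g-g\|_\cX&\le C\|g\|_\cH.\label{L2}
\end{align}

\section{Weighted estimates for the conserved quantities}\label{sec:macro}

\subsection{The macroscopic setting}

Set
\[
A_j(x_1)=D\Phi_j(\bar U)-s\mathbf 1_{j=1}I,\qquad A_j^*=D\Phi_j(U_*)-\lambda(U_*)\mathbf 1_{j=1}I,\qquad A^*(\xi)=\xi_jA_j^*.
\]
This section uses only (H2), (H3), \eqref{profile}, and the following properties, which we later verify for each model.
\begin{enumerate}
\item[(S1)] There is a smooth symmetric positive definite matrix $S(U)$ with $S(U_*)=I$ such that every $D\Phi_j(U)S(U)$ is symmetric.
\item[(S2)] There are constant real matrices $B_{jk}^*$ such that, for $\xi\neq0$, the symmetric part of $B^*(\xi)=\xi_j\xi_kB_{jk}^*$ is nonnegative and its kernel contains no eigenvector of $A^*(\xi)$.
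\item[(S3)] Uniformly in $x_1$,
\[
\Phi_1(\bar U)-\Phi_1(U_*)-s(\bar U-U_*)=B_{11}^*\bar U'+O(\delta^3).
\]
\end{enumerate}
The matrices $A_j^*$ are then symmetric, and
\begin{equation}\label{basic}
A_1^*\ge0,\qquad \ker A_1^*=\R r,\qquad r\cdot D^2\Phi_1(U_*)[r,r]=\gamma,\qquad |A_j-A_j^*|\le C\delta.
\end{equation}

By the theorem of Shizuta and Kawashima \cite{SK85}, (S2) provides a real skew-symmetric matrix $K(\xi)$, odd, homogeneous of degree one, and smooth for $\xi\ne0$, such that
\begin{equation}\label{D}
D(\xi)=B^*(\xi)+[A^*(\xi),K(\xi)]\qquad\text{satisfies}\qquad D(\xi)+D(\xi)^\top\ge c|\xi|^2I.
\end{equation}
Let $\cK,\cB,\cD$ be the Fourier multipliers with symbols $iK,B^*,D$. They preserve real functions, and $\cK$ is symmetric. Also $\cK=\p_l\cK_l$, where $\cK_l$ has the bounded symbol $\xi_lK(\xi)/|\xi|^2$. By \eqref{D},
\begin{equation}\label{comm}
[A_j^*\p_j,\cK]=\cB-\cD.
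\end{equation}
Since $A_j^*\p_j$ is skew-adjoint, every solution of $y_t+A_j^*\p_jy=H$ satisfies
\begin{equation}\label{cross}
\frac{\mathrm d}{\mathrm dt}(\cK y,y)_{H^m}=\bigl((\cB-\cD)y,y\bigr)_{H^m}+2(\cK y,H)_{H^m}.
\end{equation}

\subsection{Compressivity of the profile}

We do not need pointwise monotonicity of the profile. Define
\[
\vartheta=\max\{-r\cdot\bar U',0\}\le C\varpi,\qquad e=|\bar U'+\vartheta r|.
\]

\begin{lemma}\label{lem:profile}
For $p\in H^1(\R^d)$, put $\mathcal G(p)=\int(\vartheta|p|^2+|\p_1p|^2)\dd x$. Then
\begin{equation}\label{hardy}
\int\varpi|p|^2\dd x\le C\mathcal G(p),\qquad \int e|p|^2\dd x\le o_\delta(1)\,\mathcal G(p).
\end{equation}
\end{lemma}

\begin{proof}
Let $V_\delta(y)=\delta^{-1}(\bar U(y/\delta)-U_*)$ and $s_\delta=(s-\lambda(U_*))/\delta$. By \eqref{profile}, both are bounded, and $|V_\delta'|+|V_\delta''|\le Ce^{-c_*|y|}$. Hence every sequence $\delta\to0$ has a subsequence along which $s_\delta\to s_0$, $V_\delta\to V_0$ in $C^1_{\rm loc}$, and $V_\delta'\to V_0'$ in $L^1((1+|y|)\dd y)$. In particular, $|\int V_0'\dd y|=1$.

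Dividing (S3) by $\delta$ gives
\[
A_1^*V_\delta+\delta\bigl(\tfrac12D^2\Phi_1(U_*)[V_\delta,V_\delta]-s_\delta V_\delta\bigr)=\delta B_{11}^*V_\delta'+O(\delta^2).
\]
Thus $A_1^*V_0=0$, and $V_0=\alpha r$ for a scalar function $\alpha$. Taking the inner product with $r/\delta$ before passing to the limit, we find
\[
(r\cdot B_{11}^*r)\,\alpha'=\tfrac\gamma2\alpha^2-s_0\alpha.
\]
The coefficient on the left is positive by (S2). A bounded nonconstant solution on $\R$ lies strictly between the zeros of the right side, so $\alpha'<0$. Since the sequence was arbitrary,
\begin{equation}\label{compress}
\delta^{-1}\int_\R\vartheta\dd x_1=1+o_\delta(1),\qquad \delta^{-1}\int_\R(1+\delta|x_1|)\,e\dd x_1=o_\delta(1).
\end{equation}

For fixed $x_\perp$, average the inequality $|p(x_1)|^2\le2|p(y)|^2+2|x_1-y|\int_\R|\p_1p|^2$ with respect to $\vartheta(y)\dd y$. Using \eqref{compress} and $\int|y|\vartheta\dd y\le C$, we get
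\[
|p(x_1,x_\perp)|^2\le C\delta^{-1}(1+\delta|x_1|)\int_\R\bigl(\vartheta|p|^2+|\p_1p|^2\bigr)(y,x_\perp)\dd y.
\]
Multiplying by $\varpi$ or by $e$ and integrating proves \eqref{hardy}.
\end{proof}

\subsection{The potential energy}

Let $\cD^\dagger$ be the adjoint of $\cD$. On a finite interval $[0,t_*]$, consider
\begin{equation}\label{adjoint}
h_t=A_j^\top\p_jh-\cD^\dagger h+\varphi,\qquad h(0)=h_0,
\end{equation}
with $h_0\in H^\infty$ and $\varphi\in C_c^\infty$. By \eqref{D}, this is a strictly parabolic system with constant coefficients, plus a first-order term whose coefficients have bounded derivatives of all orders. It therefore has a solution in $C^1([0,t_*];H^m)$ for every $m$. In the rest of this section, time norms are taken over $[0,t_*]$.

\begin{proposition}\label{prop:adjoint}
With $C$ independent of $t_*$ and $\delta$,
\begin{equation}\label{adjoint-est}
\|\nabla h\|_{L^\infty L^2}+\|\nabla^2h\|_{L^2L^2}+\|\varpi^{1/2}\nabla h\|_{L^2L^2}\le C\bigl(\|\nabla h_0\|+\|\varphi\|_{L^2L^2}\bigr).
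\end{equation}
\end{proposition}

\begin{proof}
We choose a small $\kappa\in(0,1]$, then a large $\beta\ge1$, and finally a small $\delta$.

\medskip\noindent\textit{Step 1: The energy identity.}
Write $S=S(\bar U)$, and set
\[
p_j=\p_jh\quad(1\le j\le d),\qquad p_0=A_k^\top p_k,\qquad q=\varphi-\cD^\dagger h,\qquad \omega=1+\beta\int_{-\infty}^{x_1}\vartheta.
\]
Then $1\le\omega\le1+C\beta\delta$. With $\kappa_0=\kappa$ and $\kappa_1=\dots=\kappa_d=1$, define
\[
E=\frac12\sum_{j=0}^d\kappa_j\int\omega\,p_j\cdot Sp_j\dd x\approx\|\nabla h\|^2.
\]
Equation \eqref{adjoint} reads $h_t=p_0+q$, and the coefficients depend only on $x_1$. Hence
\begin{align*}
(\p_t-A_k^\top\p_k)p_j&=\p_jq+\mathbf 1_{j=1}(A_k')^\top p_k\qquad(1\le j\le d),\\
(\p_t-A_k^\top\p_k)p_0&=A_k^\top\p_kq.
\end{align*}
The matrices $SA_k^\top=A_kS$ are symmetric. Integration by parts gives $\mathrm dE/\mathrm dt=I_1+I_2$, where
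\begin{align*}
I_1&=-\frac12\sum_{j=0}^d\kappa_j\int p_j\cdot(\omega A_1S)'p_j\dd x+\int\omega\,Sp_1\cdot(A_k')^\top p_k\dd x,\\
I_2&=-\int q\cdot\p_k\bigl[\omega(Sp_k+\kappa A_kSp_0)\bigr]\dd x.
\end{align*}

\medskip\noindent\textit{Step 2: The diffusion terms.}
Since $\omega S=I+O(\beta\delta)$,
\[
\bigl|\p_k[\omega(Sp_k+\kappa A_kSp_0)]-\Delta h\bigr|\le(C\kappa+C_\beta\delta)|\nabla^2h|+C_\beta\varpi|\nabla h|,
\]
with $C$ independent of $\beta$. By \eqref{D}, $\int\cD^\dagger h\cdot\Delta h\dd x\le-c\|\nabla^2h\|^2$. Also $\|q\|\le\|\varphi\|+C\|\nabla^2h\|$. We can therefore fix $\kappa$, independently of $\beta$, so that for $\delta$ small depending on $\beta$,
\begin{equation}\label{I2}
I_2\le-c\|\nabla^2h\|^2+C\|\varphi\|^2+C_\beta\delta^2\int\varpi|\nabla h|^2\dd x.
\end{equation}

\medskip\noindent\textit{Step 3: The transport terms.}
Let $\dot A_j$ and $\dot S$ be the derivatives of $D\Phi_j$ and $S$ at $U_*$ in the direction $r$. Then
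\[
\omega'=\beta\vartheta,\qquad A_j'=-\vartheta\dot A_j+O(e+\delta\varpi),\qquad S'=-\vartheta\dot S+O(e+\delta\varpi).
\]
Freezing the remaining coefficients at $U_*$ yields
\begin{equation}\label{I1}
I_1\le\int\vartheta\,(\mathcal Q-\beta\mathcal F)(\nabla h)\dd x+C_\beta\int(e+\delta\varpi)|\nabla h|^2\dd x.
\end{equation}
Here, for $\mathsf p=(\mathsf p_1,\dots,\mathsf p_d)\in(\R^n)^d$ and $\mathsf p_0=A_k^*\mathsf p_k$,
\[
\mathcal F(\mathsf p)=\frac12\sum_{j=0}^d\kappa_j\,\mathsf p_j\cdot A_1^*\mathsf p_j,\qquad
\mathcal Q(\mathsf p)=\frac12\sum_{j=0}^d\kappa_j\,\mathsf p_j\cdot(\dot A_1+A_1^*\dot S)\mathsf p_j-\mathsf p_1\cdot\dot A_k^\top\mathsf p_k.
\]
These forms do not depend on $\beta$ or $\delta$, and $\mathcal F\ge0$ by \eqref{basic}.

Suppose that $\mathcal F(\mathsf p)=0$. Then $\mathsf p_j=\alpha_jr$ for $0\le j\le d$. Since $A_1^*r=0$, the definition of $\mathsf p_0$ becomes $\sum_{j\ge2}\alpha_jA_j^*r=\alpha_0r$. By (H3), $\alpha_2=\dots=\alpha_d=0$, and hence $\alpha_0=0$. Using \eqref{basic} again, we obtain
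\[
\mathcal Q(\mathsf p)=\bigl(\tfrac12\gamma-\gamma\bigr)\alpha_1^2=-\tfrac12\gamma|\mathsf p|^2.
\]
Thus $\mathcal F$ has a positive lower bound on the compact set $\{|\mathsf p|=1,\ \mathcal Q\ge-\gamma/4\}$. We fix $\beta$ so large that
\begin{equation}\label{finsler}
(\mathcal Q-\beta\mathcal F)(\mathsf p)\le-\tfrac14\gamma|\mathsf p|^2\qquad\text{for all }\mathsf p.
\end{equation}

\medskip\noindent\textit{Step 4: Absorption of the errors.}
By \eqref{I2}--\eqref{finsler},
\[
\frac{\mathrm dE}{\mathrm dt}+c\|\nabla^2h\|^2+\frac\gamma4\int\vartheta|\nabla h|^2\dd x\le C\|\varphi\|^2+C\int(e+\delta\varpi)|\nabla h|^2\dd x.
\]
Lemma~\ref{lem:profile} bounds the last integral by $o_\delta(1)\mathcal G(\nabla h)$, which the left side absorbs. Integration in time and the first inequality in \eqref{hardy} give \eqref{adjoint-est}.
\end{proof}

\subsection{The corrected equation and control of the \texorpdfstring{$L^2$}{L2} norm}

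\begin{proposition}\label{prop:macro}
Suppose that $z\in C([0,t_*];H^1)$, $z(0)\in\dot H^{-1}$, and
\begin{equation}\label{macro}
z_t+\p_j(A_jz)=\p_j\p_k\bigl(B_{jk}^*z+G_{jk}\bigr)+\p_j(\varpi R_j)
\end{equation}
with $G\in L^2H^1$ and $R\in L^2L^2$. Then
\begin{equation}\label{macro-est}
\|z\|_{L^\infty\dot H^{-1}}+\|z\|_{L^2L^2}\le C\Bigl(\|z(0)\|_{\dot H^{-1}}+\|z\|_{L^\infty L^2}+\|\nabla z\|_{L^2L^2}+\|G\|_{L^2H^1}+\delta\|R\|_{L^2L^2}\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Set $\tilde z=z+\cK z$ and $a_j=A_j-A_j^*$. Applying $I+\cK$ to \eqref{macro} and using \eqref{comm}, we obtain
\begin{align*}
\tilde z_t+\p_j(A_j\tilde z)+\cD\tilde z={}&\p_j(a_j\cK z)-\cK\p_j(a_jz)+(\cD\cK-\cK\cB)z\\
&+(I+\cK)\bigl(\p_j\p_kG_{jk}+\p_j(\varpi R_j)\bigr).
\end{align*}
We have $\cK=\p_l\cK_l$ and $a_j\cK z=\p_l(a_j\cK_lz)-A_j'\cK_1z$. The symbol of $\cD\cK-\cK\cB$ is homogeneous of degree three, so this operator is $\Delta$ times a first-order multiplier. The right side therefore equals $\p_j\p_k\tilde G_{jk}+\p_j(\varpi\tilde R_j)$, where
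\begin{equation}\label{tilde}
\|\tilde G\|\le C\bigl(\delta\|z\|+\|\nabla z\|+\|G\|_{H^1}+\delta^2\|R\|\bigr),\qquad \|\tilde R\|\le C(\|z\|+\|R\|).
\end{equation}

Let $h$ solve \eqref{adjoint}, and test the equation with $h(t_*-t)$. With $h$ and $\varphi$ evaluated at $t_*-t$ in the double integrals,
\[
\int\tilde z(t_*)\cdot h_0\dd x+\iint\tilde z\cdot\varphi\dd x\dd t=\int\tilde z(0)\cdot h(t_*)\dd x+\iint\bigl(\tilde G_{jk}\cdot\p_j\p_kh-\varpi\tilde R_j\cdot\p_jh\bigr)\dd x\dd t.
\]
Use \eqref{adjoint-est} and $\varpi^{1/2}\le\delta$, and take the supremum over $h_0$ and $\varphi$. The same argument applies on every shorter interval, so
\[
\|\tilde z\|_{L^\infty\dot H^{-1}}+\|\tilde z\|_{L^2L^2}\le C\bigl(\|\tilde z(0)\|_{\dot H^{-1}}+\|\tilde G\|_{L^2L^2}+\delta\|\tilde R\|_{L^2L^2}\bigr).
\]
Finally, $\|\tilde z-z\|_{\dot H^{-1}}\le C\|z\|$ and $\|\tilde z-z\|\le C\|\nabla z\|$. Inserting \eqref{tilde} and absorbing $C\delta\|z\|_{L^2L^2}$ proves \eqref{macro-est}.
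\end{proof}

\section{Linear estimates for the Boltzmann equation}\label{sec:B}

\subsection{Collision estimates}

Write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the inner product and norm of $L^2_v$. Set
\[
\Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g),\qquad L=-2\Gamma(\sqrt\mu,\cdot),\qquad \bar f=\mu^{-1/2}(\bar F-\mu),\qquad \hat v=v-se_1.
\]
The perturbation satisfies
\begin{equation}\label{pert}
f_t+\hat v_j\p_jf+Lf=2\Gamma(\bar f,f)+\cN(f),\qquad \cN(f)=\Gamma(f,f).
\end{equation}
Let $\psi=(\psi_1,\dots,\psi_5)$ be an orthonormal basis of $\ker L=\sqrt\mu\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$. We use the conserved variables $U=\langle\psi,F/\sqrt\mu\rangle$, so that
\[
z=\langle\psi,f\rangle,\qquad f=z\cdot\psi+f^\perp,\qquad \langle\psi,\Gamma(f,g)\rangle=0.
\]

Let $\nu(v)\approx\langle v\rangle$ be the collision frequency and $|g|_\nu=|\nu^{1/2}g|$. The operator $L$ is self-adjoint, and Grad's classical estimates \cite[Chapter 3]{Gl96} give
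\begin{equation}\label{coerc}
\langle Lg,g\rangle\ge c|g^\perp|_\nu^2,\qquad \langle Lg,\nu^2g\rangle\ge\tfrac12|\nu^{3/2}g|^2-C|g|^2.
\end{equation}
We also need
\begin{equation}\label{gamma}
|\nu^{\ell-1}\Gamma(f,g)|\le C_\ell\bigl(|\nu^\ell f|\,|g|+|f|\,|\nu^\ell g|\bigr),\qquad \ell\ge0.
\end{equation}
This is immediate for the loss terms. By Cauchy--Schwarz, the square of a gain term is at most $C\nu(v)^2\iint f(\tilde v)^2g(\tilde v_*)^2\dd\sigma\dd v_*$, or the same expression with $f$ and $g$ exchanged. Then \eqref{gamma} follows from $\nu(v)\le C(\nu(\tilde v)+\nu(\tilde v_*))$ and the measure-preserving substitution $(v,v_*)\mapsto(\tilde v,\tilde v_*)$.

By \eqref{kprofile}, $|\nu^2\p_1^k\bar f|\le C\delta$ for $k\le2$. Hence
\begin{equation}\label{background}
\|\nu^{\ell-1}\Gamma(\bar f,f)\|_\cH\le C\delta\|\nu^\ell f\|_\cH,\qquad 0\le\ell\le2.
\end{equation}
With $\ell=1/2$, this and \eqref{coerc} solve the linear part of \eqref{pert} by contraction, in the class $f\in C([0,1];\cH)$, $\nu^{1/2}f\in L^2(0,1;\cH)$. Iterating in time defines $T(t)$.

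\subsection{The macroscopic structure}

For $U$ near $U_*$, set
\[
m(U)=\mu^{-1/2}(M_U-\mu),\qquad L_U=L-2\Gamma(m(U),\cdot).
\]
The map $m$ is smooth into every polynomially weighted $L^2_v$ space, and $Dm(U_*)z=z\cdot\psi$. The identity $Q(M_U,M_U)=0$ and its derivative give
\[
Lm(U)=\Gamma(m(U),m(U)),\qquad L_UDm(U)z=0.
\]
By \eqref{coerc} and \eqref{gamma}, the form $\langle L_U\cdot,\cdot\rangle$ is bounded and coercive on $\mathcal V=\{g:g=g^\perp,\ |g|_\nu<\infty\}$. The Lax--Milgram lemma gives $\chi_j(U)\in\mathcal V^5$, smooth in $U$, with $\langle\chi_j(U),L_Ug\rangle=\langle v_j\psi,g\rangle$ for all $g\in\mathcal V$. Taking $g=f-Dm(U)z$, we obtain the exact flux formula
\begin{equation}\label{flux}
\langle v_j\psi,f\rangle=D\Phi_j(U)z+\langle\chi_j(U),L_Uf\rangle.
\end{equation}
Put $\chi_j^*=\chi_j(U_*)=L^{-1}(v_j\psi)^\perp$, and define
\[
B_{jk}^*z=\langle\chi_j^*,v_k\,z\cdot\psi\rangle=\langle\chi_j^*,\hat v_k\,z\cdot\psi\rangle.
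\]

\begin{lemma}\label{lem:structure}
Properties \textup{(H2), (H3)}, and \textup{(S1)--(S3)} hold. Moreover, $\bar g=\bar f-m(\bar U)$ satisfies $|\bar g|_\nu\le C\varpi$.
\end{lemma}

\begin{proof}
Let $\phi=\psi/\sqrt\mu$. The function $\log M_U$ is a linear combination of the $\phi_i$. Differentiating with respect to its coefficients shows that
\[
S(U)=\int\phi\otimes\phi\,M_U\dd v\qquad\text{satisfies}\qquad D\Phi_j(U)S(U)=\int v_j\,\phi\otimes\phi\,M_U\dd v.
\]
This proves (S1).

The acoustic eigenvalue $\lambda(U_*)=-\sqrt{5/3}$ of the Euler system is simple and genuinely nonlinear, which is (H2). Its eigenfunction $r\cdot\psi$ is a multiple of $(|v|^2-\sqrt{15}\,v_1)\sqrt\mu$. For $\zeta\neq0$ put $v_\zeta=\sum_{j\ge2}\zeta_jv_j$. Then $v_\zeta\sqrt\mu\in\ker L$ is orthogonal to $r\cdot\psi$ but not to $v_\zeta\,r\cdot\psi$. This proves (H3).

We have $z\cdot B^*(\xi)z=\langle L^{-1}g,g\rangle\ge0$, where $g=(\xi_jv_j\,z\cdot\psi)^\perp$. If $g=0$ and $\xi_jD\Phi_j(U_*)z=\tau z$, then $(\xi_jv_j-\tau)\,z\cdot\psi=0$, which forces $z=0$. This proves (S2).

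The profile equation and its derivative can be written as
\begin{equation}\label{prof-eq}
L_{\bar U}\bar g=-\hat v_1\bar f'+\Gamma(\bar g,\bar g),\qquad L\bar f'=-\hat v_1\bar f''+2\Gamma(\bar f,\bar f').
\end{equation}
Here $\bar g\in\mathcal V$, $|\bar g|\le C\delta$, and $\hat v_1/\nu$ is bounded. Testing the two equations with $\bar g$ and $(\bar f')^\perp$ and using \eqref{kprofile} gives $|\bar g|_\nu\le C\varpi$ and $|(\bar f')^\perp|_\nu\le C\delta^3$. The flux $\langle\hat v_1\psi,\bar f\rangle$ is constant in $x_1$, and it vanishes at the end state $U_*$. By \eqref{flux} and \eqref{prof-eq},
\[
\Phi_1(\bar U)-\Phi_1(U_*)-s(\bar U-U_*)=-\langle v_1\psi,\bar g\rangle=\bigl\langle\chi_1(\bar U),\hat v_1\bar f'-\Gamma(\bar g,\bar g)\bigr\rangle=B_{11}^*\bar U'+O(\delta^3).
\]
This is (S3).
\end{proof}

\subsection{The combined energy estimate}

\begin{proposition}\label{prop:B}
The linearized Boltzmann flow satisfies \eqref{L1} and \eqref{L2}.
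\end{proposition}

\begin{proof}
Let $f(t)=T(t)g$ and $\mathcal M=\|\nu^{1/2}f^\perp\|_\cH$.

\medskip\noindent\textit{Step 1: The Sobolev energy.}
This step follows the compensating function method \cite{Ka90}. By \eqref{coerc} and \eqref{background},
\begin{equation}\label{Ben}
\frac{\mathrm d}{\mathrm dt}\|f\|_\cH^2+c\mathcal M^2\le C\delta\|z\|_{H^2}^2.
\end{equation}
Set $Y_j^*=\langle\chi_j^*,f^\perp\rangle$. Pairing the equation with $\psi$ and with $\chi_j^*$ gives
\begin{align*}
z_t+A_k^*\p_kz&=(s-\lambda(U_*))\p_1z-\p_k\langle v_k\psi,f^\perp\rangle,\\
\p_tY_j^*+B_{jk}^*\p_kz&=\bigl\langle\chi_j^*,\,2\Gamma(\bar f,f)-\hat v_k\p_kf^\perp-Lf^\perp\bigr\rangle.
\end{align*}
Both right sides are bounded in $H^1$ by $C(\mathcal M+\delta\|z\|_{H^2})$. Define
\[
\mathcal I=(\cK z,z)_{H^1}+(Y_j^*,\p_jz)_{H^1},\qquad |\mathcal I|\le C\|f\|_\cH^2.
\]
In $\mathrm d\mathcal I/\mathrm dt$, the term $(\cB z,z)_{H^1}$ from \eqref{cross} cancels $-(B_{jk}^*\p_kz,\p_jz)_{H^1}$. The term $(Y_j^*,\p_jz_t)_{H^1}$ is at most $C\mathcal M\|z_t\|_{H^1}$ after an integration by parts. Thus \eqref{D} and Young's inequality give
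\[
\frac{\mathrm d\mathcal I}{\mathrm dt}+c\|\nabla z\|_{H^1}^2\le C\mathcal M^2+C\delta\|z\|_{H^2}^2.
\]
Add a small multiple of this inequality to \eqref{Ben}. On any interval $[0,t_*]$ we obtain
\begin{equation}\label{Bsob}
\|f\|_{L^\infty\cH}+\|\nabla z\|_{L^2H^1}+\|\mathcal M\|_{L^2}\le C\|g\|_\cH+C\delta^{1/2}\|z\|_{L^2L^2}.
\end{equation}

\medskip\noindent\textit{Step 2: Reduction to \eqref{macro}.}
Write $\chi_j=\chi_j(\bar U)$ and $Y_j=\langle\chi_j,f\rangle=\langle\chi_j,f^\perp\rangle$. The linearized equation is
\[
L_{\bar U}f=-f_t-\hat v_k\p_kf+2\Gamma(\bar g,f).
\]
Substituting it into \eqref{flux} gives
\[
\langle\hat v_j\psi,f\rangle=A_jz-\p_tY_j-\p_k\langle\hat v_k\chi_j,f\rangle+\langle\hat v_1\chi_j',f\rangle+2\langle\chi_j,\Gamma(\bar g,f)\rangle.
\]
Since $z_t+\p_j\langle\hat v_j\psi,f\rangle=0$, the variable $z^\sharp=z-\p_jY_j$ solves \eqref{macro} with
\begin{align*}
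G_{jk}&=\langle\hat v_k\chi_j,f\rangle-B_{jk}^*z^\sharp-A_jY_k,\\
\varpi R_j&=A_j'Y_1-\langle\hat v_1\chi_j',f\rangle-2\langle\chi_j,\Gamma(\bar g,f)\rangle.
\end{align*}
By the definition of $B_{jk}^*$, the part of $G_{jk}$ that involves $z$ is $\langle\hat v_k(\chi_j-\chi_j^*),z\cdot\psi\rangle$. We have $|\chi_j-\chi_j^*|_\nu\le C\delta$ and, by Lemma~\ref{lem:structure}, $|A_j'|+|\chi_j'|_\nu+|\bar g|_\nu\le C\varpi$. Consequently,
\begin{gather*}
\|G\|_{H^1}\le C(\delta\|z\|_{H^1}+\mathcal M),\qquad \|R\|\le C(\|z\|+\mathcal M),\\
\|z^\sharp-z\|_{\dot H^{-1}}+\|z^\sharp-z\|_{H^1}\le C\|f^\perp\|_\cH.
\end{gather*}

\medskip\noindent\textit{Step 3: Closing the estimate.}
Proposition~\ref{prop:macro} applied to $z^\sharp$, together with \eqref{Bsob}, yields
\[
\|z\|_{L^\infty\dot H^{-1}}+\|z\|_{L^2L^2}\le C\|g\|_\cX+C\delta^{1/2}\|z\|_{L^2L^2}.
\]
Absorbing the last term, returning to \eqref{Bsob}, and letting $t_*\to\infty$ proves \eqref{L1}. For $t\le1$, \eqref{Ben} gives $\|f(t)\|_\cH\le C\|g\|_\cH$. Since $z(t)-z(0)=-\p_j\int_0^t\langle\hat v_j\psi,f\rangle\dd\tau$, this also proves \eqref{L2}.
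\end{proof}

\section{Energy estimates for hyperbolic--parabolic systems}\label{sec:V}

\subsection{The perturbation equation}

Let $W_*=W(U_*)$ and $\bar W=W(\bar U)$. After a block diagonal linear change of $W$ and a linear change of $U$, we may assume that $\mathsf A_0(W_*)=I$ and $DW(U_*)=I$. Then (S1) holds with
\[
S=(DW)^{-1}\mathsf A_0^{-1}(DW)^{-\top}.
\]
Set $B_{jk}^*=B_{jk}(U_*)$. Since $B^*(\xi)=\operatorname{diag}(0,\xi_j\xi_k\mathsf b_{jk}(W_*))$, property (S2) follows from (H1). Property (S3) follows from the integrated profile equation and \eqref{profile}.

The perturbation $z=f=U-\bar U$ satisfies
\begin{equation}\label{Vpert}
z_t+\p_j(A_jz)=\p_j\bigl(B_{jk}(\bar U)\p_kz+C_jz\bigr)+\cN(z),\qquad \cN(z)=\p_jN_j,
\end{equation}
where $C_jz=DB_{j1}(\bar U)[z]\bar U'$. By Taylor's formula,
\begin{equation}\label{Nj}
N_j=n_j(x_1,z)[z,z]+n_{jk}(x_1,z)[z,\p_kz].
\end{equation}
The coefficients in \eqref{Nj} have bounded derivatives of all orders for small $z$, uniformly in $\delta$.

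\subsection{The Sobolev energy and the linearized flow}

The next lemma is Kawashima's energy estimate \cite{Ka83}, with the dependence on $\delta$ recorded.

\begin{lemma}\label{lem:V}
Consider either of the following cases:
\begin{enumerate}
\item[(i)] $z$ solves \eqref{Vpert} without $\cN$, $y=DW(\bar U)z$, $m=2$, and $\eta=\delta$;
\item[(ii)] $z$ solves \eqref{Vpert}, $y=W(\bar U+z)-\bar W$, $m=4$, and $\eta=\delta+\|y\|_{H^4}$.
\end{enumerate}
As long as $\eta$ is small, there is a functional $\mathcal E\approx\|y\|_{H^m}^2\approx\|z\|_{H^m}^2$ such that
\begin{equation}\label{Ven}
\frac{\mathrm d\mathcal E}{\mathrm dt}+c\|\nabla y\|_{H^{m-1}}^2\le C\eta\|y\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Linearizing \eqref{normal} in case (i), or subtracting the profile equation in case (ii), gives
\[
y_t+\hat A_j\p_jy-\hat B_{jk}\p_j\p_ky=G,\qquad \hat A_j=\mathsf A_0^{-1}\mathsf A_j-s\mathbf 1_{j=1}I,\quad \hat B_{jk}=\mathsf A_0^{-1}\mathsf B_{jk}.
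\]
The matrices are evaluated at $\bar W$ and at $\bar W+y$, respectively. They differ from their frozen values by $O(\eta)$, and their first derivatives in $t$ and $x$ are $O(\eta)$ in $L^\infty$. In case (ii) this uses $H^4\subset W^{2,\infty}$.

Each term of $G$ is either quadratic in $\nabla y$ or contains a derivative of $\bar W$. The block $G^I$ contains no derivative of $y$, and $G^{II}$ contains only first derivatives. The Moser inequalities give, for $|\alpha|\le m$,
\begin{gather*}
\|G^I\|_{H^m}+\|G^{II}\|_{H^{m-1}}+\|[\p^\alpha,\hat A_j]\p_jy\|\le C\eta\|y\|_{H^m},\\
\|[\p^\alpha,\hat B_{jk}]\p_j\p_ky\|\le C\eta\|y^{II}\|_{H^{m+1}}.
\end{gather*}
Apply $\p^\alpha$ to the equation and pair with $\mathsf A_0\p^\alpha y$. Integrate by parts in the symmetric transport term, in the viscous term, and, when $|\alpha|=m$, in the term containing $G^{II}$. The ellipticity of $\mathsf b_{jk}(W_*)$ yields
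\[
\frac{\mathrm d}{\mathrm dt}\sum_{|\alpha|\le m}\int\p^\alpha y\cdot\mathsf A_0\p^\alpha y\dd x+c\|\nabla y^{II}\|_{H^m}^2\le C\eta\|y\|_{H^m}^2.
\]
Next, $\|y_t+A_j^*\p_jy\|_{H^{m-1}}\le C\|\nabla y^{II}\|_{H^m}+C\eta\|y\|_{H^m}$. By \eqref{cross} and \eqref{D},
\[
\frac{\mathrm d}{\mathrm dt}(\cK y,y)_{H^{m-1}}+c\|\nabla y\|_{H^{m-1}}^2\le C\|\nabla y^{II}\|_{H^m}^2+C\eta\|y\|_{H^m}^2.
\]
Adding a small multiple of this inequality to the preceding one proves \eqref{Ven}.
\end{proof}

\begin{proposition}\label{prop:V}
The linearized flow of \eqref{Vpert} satisfies \eqref{L1} and \eqref{L2}.
\end{proposition}

\begin{proof}
The linear problem is well posed in $H^2$ \cite{Ka83}. Let $z=T(t)g$. Since $\|\nabla z\|_{H^1}\le C\|\nabla y\|_{H^1}+C\delta\|y\|$, Lemma~\ref{lem:V}(i) gives
\[
\|z\|_{L^\infty H^2}+\|\nabla z\|_{L^2H^1}\le C\|g\|_{H^2}+C\delta^{1/2}\|z\|_{L^2L^2}.
\]
The linear equation has the form \eqref{macro}, with
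\[
G_{jk}=(B_{jk}(\bar U)-B_{jk}^*)z,\qquad \varpi R_j=\bigl(C_j-B_{j1}(\bar U)'\bigr)z.
\]
Thus $\|G\|_{H^1}\le C\delta\|z\|_{H^1}$ and $\|R\|\le C\|z\|$. Proposition~\ref{prop:macro} and absorption of $C\delta^{1/2}\|z\|_{L^2L^2}$ prove \eqref{L1}. For $t\le1$, \eqref{Ven} gives $\|z(t)\|_{H^2}\le C\|g\|_{H^2}$. Moreover, $z(t)-g$ is the divergence of a field whose $L^2$ norm is at most $C\int_0^1\|z\|_{H^1}\dd\tau$. This proves \eqref{L2}.
\end{proof}

\section{Global stability and decay}\label{sec:global}

We now treat the two models together. Let $\Lambda$ be the multiplier with symbol $\min\{1,|\zeta|\}$. For $\rho\in\{1,\frac12,\frac14,\dots\}$, let $\Pi_\rho$ be the projection onto the frequencies where this symbol lies in $(\rho/2,\rho]$. These operators commute with $T(t)$, because the profile does not depend on $x_\perp$. Set
\[
\|f\|_\cZ=\sum_\rho\rho^{(d-1)/2}\|\Pi_\rho f\|_\cH\le C\|f\|_\cH.
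\]
By Cauchy--Schwarz in Fourier space, this norm controls the norm of $L^\infty_xL^2_v$ for \eqref{boltz} and that of $L^\infty$ for \eqref{vcl}. We also use the elementary bound
\begin{equation}\label{bern}
\|\Pi_\rho b\|_{H^k}\le C\rho^{(d-1)/2}\|b\|_{L^1_{x_\perp}H^k_{x_1}},\qquad \rho<1.
\end{equation}

\subsection{Local existence and nonlinear estimates}

\begin{lemma}\label{lem:nonlinear}
There is $\varepsilon_1>0$ such that data with $\|f_0\|_\cY<\varepsilon_1$ generate a unique local solution, continuous in $\cY$, which can be continued as long as $\|f(t)\|_\cY\le\varepsilon_1$. On such an interval,
\begin{gather}
\|f(t)\|_\cY^2\le Ce^{-ct}\|f_0\|_\cY^2+C\int_0^te^{-c(t-\tau)}\|f(\tau)\|_\cH^2\dd\tau,\label{damping}\\
\|\Pi_\rho\cN(f)\|_\cX\le C\rho^{(d-1)/2}\|f\|_\cY^2,\qquad \|\cN(f)\|_\cX\le C\|f\|_\cY\|f\|_\cZ.\label{N}
\end{gather}
\end{lemma}

\begin{proof}
\textit{Step 1: Viscous conservation laws.}
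Local existence and continuation follow from the standard theory of \eqref{normal} in \cite{Ka83}; the profile only adds smooth bounded coefficients. Lemma~\ref{lem:V}(ii) gives $\mathrm d\mathcal E/\mathrm dt+c\mathcal E\le C\|z\|^2$, and hence \eqref{damping}.

We have $\|\p_jN_j\|_\cX\le C\|N\|_{H^3}$, and likewise after applying $\Pi_\rho$. By \eqref{Nj} and the algebra property in $x_1$, $\|N\|_{L^1_{x_\perp}H^3_{x_1}}\le C\|z\|_{H^4}^2$. Every derivative of $N$ of order at most three is a sum of products, with bounded coefficients, of at least two factors $\p^\alpha z$ of total order at most four. The Gagliardo--Nirenberg inequalities therefore give $\|N\|_{H^3}\le C\|z\|_{L^\infty}\|z\|_{H^4}$. Together with \eqref{bern}, this proves \eqref{N}.

\medskip\noindent\textit{Step 2: The Boltzmann equation.}
For scalar functions,
\begin{equation}\label{product}
\|\Pi_\rho(b_1b_2)\|_{H^2}\le C\rho^{(d-1)/2}\|b_1\|_{H^2}\|b_2\|_{H^2},\qquad \|b_1b_2\|_{H^2}\le C\|b_1\|_{H^2}\|b_2\|_\cZ.
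\end{equation}
The first bound follows from \eqref{bern} and the algebra property of $H^2(\R)$ and $H^2(\R^d)$. For the second, decompose $b_2=\sum_\rho\Pi_\rho b_2$. The term $\rho=1$ is covered by the algebra property. For $\rho<1$, $\Pi_\rho b_2$ is an integral over $|\zeta|\le\rho$ of functions $e^{i\zeta\cdot x_\perp}b_\zeta(x_1)$. Multiplication by such a function has norm at most $C\|b_\zeta\|_{H^2(\R)}$ on $H^2(\R^d)$. Cauchy--Schwarz in $\zeta$ then gives the factor $\rho^{(d-1)/2}$.

By \eqref{gamma}, the Fourier transforms in $x$ satisfy
\[
|\nu^{\ell-1}\widehat{\Gamma(f,g)}|\le C\bigl(|\nu^\ell\hat f|*|\hat g|+|\hat f|*|\nu^\ell\hat g|\bigr).
\]
We apply \eqref{product} to the scalar functions whose Fourier transforms appear on the right. Since $\Gamma$ has no conserved moments, its $\cX$ and $\cH$ norms agree, and the choice $\ell=1$ proves \eqref{N}. The choice $\ell=3/2$ gives
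\begin{equation}\label{wgamma}
\|\nu^{1/2}\Gamma(f,g)\|_\cH\le C\bigl(\|\nu^{3/2}f\|_\cH\|g\|_\cH+\|f\|_\cH\|\nu^{3/2}g\|_\cH\bigr).
\end{equation}
By \eqref{coerc}, a solution of $f_t+\hat v_j\p_jf+Lf=H$ obeys
\[
\frac{\mathrm d}{\mathrm dt}\|\nu f\|_\cH^2+\frac12\|\nu^{3/2}f\|_\cH^2\le C\|f\|_\cH^2+C\|\nu^{1/2}H\|_\cH^2.
\]
With \eqref{background} and \eqref{wgamma}, this solves \eqref{pert} for small data by contraction on a unit time interval, in the class of Theorem~\ref{thm:B}. For $H=2\Gamma(\bar f,f)+\Gamma(f,f)$, the last term is at most $C(\delta+\varepsilon_1)^2\|\nu^{3/2}f\|_\cH^2$. Absorbing it and using $\nu\ge c$ proves \eqref{damping}.
\end{proof}

\subsection{Transverse frequency decomposition and decay}

\begin{lemma}\label{lem:decay}
For $t\ge0$,
\begin{equation}\label{decay1}
\|T(t)g\|_\cH\le C(1+t)^{-1/4}\|g\|_\cX,\qquad \|T(t)g\|_\cH\le C(1+t)\|g\|_\cH.
\end{equation}
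If $g=\Pi_\rho g$, then
\begin{equation}\label{decay2}
(1+t)^{1/4}\|T(t)g\|_\cH+\|T(\cdot)g\|_{L^2(t,\infty;\cH)}\le C(1+\rho^2t)^{-2}\|g\|_\cX.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $J:\cH\to\cX$ is bounded and commutes with the flow. Using both parts of \eqref{L1},
\begin{equation}\label{J}
t\|JT(t)g\|_\cX^2\le C\int_0^t\|JT(\tau)g\|_\cX^2\dd\tau\le C\int_0^t\|T(\tau)g\|_\cH^2\dd\tau\le C\|g\|_\cX^2.
\end{equation}

First take $J=T(1)-I$, which is admissible by \eqref{L2}. Put $b_i=\|T(i)g\|_\cH$ for integers $i\ge0$. By \eqref{L2}, $b_i\le C\|T(\tau)g\|_\cH$ for $i\ge1$ and $\tau\in[i-1,i]$. Hence \eqref{L1} gives $\sum_ib_i^2\le C\|g\|_\cX^2$. Applying this bound to $JT(k)g$ and using \eqref{J}, we find $\sum_{i\ge k}|b_{i+1}-b_i|^2\le Ck^{-1}\|g\|_\cX^2$ for $k\ge1$. By Cauchy--Schwarz,
\[
b_k^2=\sum_{i\ge k}(b_i-b_{i+1})(b_i+b_{i+1})\le Ck^{-1/2}\|g\|_\cX^2.
\]
Also, $T(k)g=g+\sum_{i<k}T(i)Jg$ gives $b_k\le C(1+k)\|g\|_\cH$. Intermediate times are covered by \eqref{L2}, which proves \eqref{decay1}.

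Next take $J=\Lambda$, which is admissible since $\|\Lambda z\|_{\dot H^{-1}}\le\|z\|$. For $g=\Pi_\rho g$, \eqref{J} and \eqref{L1} give $\|T(t)g\|_\cX\le C(1+\rho^2t)^{-1/2}\|g\|_\cX$. Applying this four times, on intervals of length $t/4$, improves the exponent from $1/2$ to $2$. Then \eqref{decay2} follows from \eqref{decay1} applied to $T(t/2)g$ and \eqref{L1} applied to $T(t)g$.
\end{proof}

\begin{lemma}\label{lem:data}
The data in Theorems~\ref{thm:B} and \ref{thm:V} satisfy
\[
\|\Pi_\rho f_0\|_\cH\le C\varepsilon\rho^{(d-1)/2},\qquad \|\Pi_\rho f_0\|_\cX\le C\varepsilon\rho^{(d-2)/2}.
\]
\end{lemma}\begin{proof}
The case $\rho=1$ is clear. For $\rho<1$, the first bound follows from \eqref{bern}, since $\langle x_\perp\rangle^{-2}\in L^2(\R^{d-1})$. Since $d\le3$, we also have $\|z_0\|_{L^1}\le C\varepsilon$, so
\[
\|\Pi_\rho z_0\|_{\dot H^{-1}}^2\le C\varepsilon^2\int_{\rho/2<|\zeta|\le\rho}\int_\R\frac{\mathrm d\xi_1\dd\zeta}{\xi_1^2+|\zeta|^2}\le C\varepsilon^2\rho^{d-2}.\qedhere
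\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:B} and \ref{thm:V}]
We work on the maximal interval on which $\|f\|_\cY\le\varepsilon_1$. There,
\begin{equation}\label{duhamel}
f(t)=T(t)f_0+\int_0^tT(t-\tau)\cN(f(\tau))\dd\tau.
\end{equation}
We shall sum over frequencies by means of
\begin{equation}\label{sum}
\sum_\rho\rho^b(1+\rho^2t)^{-2}\le C_b(1+t)^{-b/2},\qquad 0<b<4.
\end{equation}

\medskip\noindent\textit{Step 1: Three dimensions.}
By \eqref{decay2}, \eqref{sum}, Lemma~\ref{lem:data}, and the first bound in \eqref{N},
\begin{align*}
(1+t)^{1/2}\|T(t)f_0\|_\cH+(1+t)\|T(t)f_0\|_\cZ&\le C\varepsilon,\\
(1+t)^{3/4}\|T(t)\cN(f)\|_\cH+(1+t)^{5/4}\|T(t)\cN(f)\|_\cZ&\le C\|f\|_\cY^2.
\end{align*}
Let $\Theta(t)=\sup_{\tau\le t}(1+\tau)^{1/2}\|f(\tau)\|_\cY$. Then \eqref{duhamel} gives
\begin{align*}
\|f(t)\|_\cH&\le C\varepsilon(1+t)^{-1/2}+C\Theta(t)^2\int_0^t(1+t-\tau)^{-3/4}(1+\tau)^{-1}\dd\tau\\
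&\le C\bigl(\varepsilon+\Theta(t)^2\bigr)(1+t)^{-1/2}.
\end{align*}
By \eqref{damping}, $\Theta\le C(\varepsilon+\Theta^2)$. For small $\varepsilon_*$, continuity yields $\Theta\le C\varepsilon<\varepsilon_1$, so the solution is global. Using \eqref{duhamel} once more,
\[
\|f(t)\|_\cZ\le C\varepsilon(1+t)^{-1}+C\varepsilon^2\int_0^t(1+t-\tau)^{-5/4}(1+\tau)^{-1}\dd\tau\le C\varepsilon(1+t)^{-1}.
\]
This proves both theorems for $d=3$.

\medskip\noindent\textit{Step 2: Linear bounds in two dimensions.}
Since $a<1/4$, we can choose $q>2$, with conjugate exponent $q'$, such that
\begin{equation}\label{q}
a+\frac1{q'}-\frac12<\frac14.
\end{equation}
On a time interval starting at $0$, define the norm
\[
\mathsf N(f)=\sup_t(1+t)^a\|f(t)\|_\cH+\|f\|_{L^q\cH}+\|(1+t)^af\|_{L^{q'}\cZ}.
\]
We claim that, on $[0,\infty)$,
\begin{equation}\label{lin2d}
\mathsf N(T(\cdot)g)\le C\|g\|_\cX,\qquad \mathsf N(T(\cdot)f_0)\le C\varepsilon.
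\end{equation}
The interval $[0,1]$ is covered by \eqref{L2}. For $\tau\ge1$, \eqref{decay2} and \eqref{sum} give
\[
\|T(\cdot)g\|_{L^2(\tau,2\tau;\cZ)}\le C\tau^{-1/4}\sup_\rho\|\Pi_\rho g\|_\cX.
\]
Apply H\"older's inequality on $[\tau,2\tau]$ and sum over dyadic $\tau$. By \eqref{q} and Lemma~\ref{lem:data}, this bounds the third term of $\mathsf N$ in both parts of \eqref{lin2d}. For $g\in\cX$, the first two terms are bounded by \eqref{decay1} and \eqref{L1}.

It remains to bound the first two terms for $f_0$, which need not belong to $\cX$. Given $\tau\ge1$, let $f_0^\flat=\sum_{\rho\le\tau^{-4}}\Pi_\rho f_0$. By Lemma~\ref{lem:data},
\[
\|f_0^\flat\|_\cH\le C\varepsilon\tau^{-2},\qquad \|f_0-f_0^\flat\|_\cX\le C\varepsilon\log(2+\tau).
\]
Apply the second bound in \eqref{decay1} to $f_0^\flat$. Apply the first bound, and \eqref{L1}, to $f_0-f_0^\flat$. This gives
\[
\tau^{1/4}\|T(\cdot)f_0\|_{L^\infty(\tau,2\tau;\cH)}+\|T(\cdot)f_0\|_{L^2(\tau,2\tau;\cH)}\le C\varepsilon\log(2+\tau).
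\]
Since $a<1/4$, the first term of $\mathsf N$ is bounded. By interpolation, the norm in $L^q(\tau,2\tau;\cH)$ is at most $C\varepsilon\tau^{-(1-2/q)/4}\log(2+\tau)$, which is summable over dyadic $\tau$. This proves \eqref{lin2d}.

\medskip\noindent\textit{Step 3: The nonlinear estimate in two dimensions.}
Let $\Theta(t)$ now denote $\mathsf N(f)$ on $[0,t]$. Young's convolution inequality in $L^{q/2}$, applied to \eqref{damping}, gives $\|f\|_{L^q(0,t;\cY)}\le C(\varepsilon+\Theta(t))$. In \eqref{duhamel} we use Minkowski's inequality, \eqref{lin2d}, and $1+t\le(1+t-\tau)(1+\tau)$. With the second bound in \eqref{N}, we obtain
\begin{align*}
\Theta(t)&\le C\varepsilon+C\int_0^t(1+\tau)^a\|\cN(f(\tau))\|_\cX\dd\tau\\
&\le C\varepsilon+C\|f\|_{L^q(0,t;\cY)}\|(1+\tau)^af\|_{L^{q'}(0,t;\cZ)}\le C\varepsilon+C\bigl(\varepsilon+\Theta(t)\bigr)\Theta(t).
\end{align*}
For small $\varepsilon_*$, continuity gives $\Theta\le C\varepsilon$. Then \eqref{damping} yields $\|f(t)\|_\cY\le C\varepsilon(1+t)^{-a}<\varepsilon_1$. The solution is therefore global and decays at the stated rate. All constants are independent of $\delta\in(0,\delta_*]$.
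\end{proof}

\end{document}
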